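\documentclass[12pt, reqno]{amsart}

\usepackage[margin=.9in, a4paper]{geometry}
\usepackage{amssymb}
\usepackage{cite}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\id}{\mathrm{id}}
\newcommand{\rme}{\mathrm e}
\newcommand{\rmi}{\mathrm i}
\newcommand{\rmd}{\mathrm d}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\uqlsln}{\mathrm U_q(\mathcal L(\mathfrak{sl}_n))}
\newcommand{\uqlg}{\mathrm U_q(\mathcal L(\mathfrak g))}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sn}{sn}
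\DeclareMathOperator{\snh}{snh}

\title[Mass gap and correlation functions for higher rank]{Functional relations, the mass gap\\ and correlation functions for higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Spin chains defined by a regular unitary solution of the Yang--Baxter equation which is periodic in the rapidity are considered. This class contains massive chains associated with quantum loop algebras of all types, and the XYZ chain. It is proved that every such chain has a spectral gap, and that along a family of such chains the periodic ground states are related by quasi-local automorphisms, so that they can be read off from the crystal limit. For the quantum group $\uqlsln$, with any $n \ge 2$ and any $0 < q < 1$, it is proved that there are exactly $n$ pure periodic ground states, and that their correlation functions are the traces of vertex operators conjectured by the Kyoto school. The Bethe ansatz is not used.
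\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Baxter's method of commuting transfer matrices \cite{Bax82} solves a lattice model in two steps. One derives functional relations at finite size, and then one passes to the infinite system. The first step has become a part of representation theory. Following Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ99}, Boos, G\"ohmann, Kl\"umper, Nirov and Razumov carried it out in a universal form for $\mathrm U_q(\mathcal L(\mathfrak{sl}_3))$ \cite{BGKNR14}, and Frenkel and Hernandez proved Baxter's relations for all untwisted types \cite{FH15}. The second step is still largely heuristic. It rests on assumptions about zeros of eigenvalues, strings of Bethe roots or limits of corner transfer matrices. Yet it is this step that gives the ground states, the mass gap and the correlation functions, which are a main motivation for the study of functional relations at higher rank \cite{BGKNR14, BHN18, KNR20}.

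For massive chains the expected answer has long been known. The Bethe ansatz predicts a gap in the whole massive regime \cite{JKM73, BdVV83}. The Kyoto school conjectured that the space of states of a half-infinite chain is an integrable highest weight module, and that correlation functions are traces of products of vertex operators over this module \cite{DFJMN93, JMMN92, JM95}. The extension to $\mathfrak{sl}_n$ is due to Date and Okado \cite{DO94} and Koyama \cite{Koy94}. The algebraic side of this picture is well established, and Etingof proved a conjecture about long products of vertex operators that belongs to it \cite{Eti94}. The problem is to connect it with the Hamiltonian.

Rigorous results are of two kinds. Near the crystal limit $q = 0$ one has convergent expansions \cite{BKU96, DFF96}. For the spin-$1/2$ XXZ chain and the six-vertex model much more is known. The correlation functions were rederived by the algebraic Bethe ansatz \cite{KMT00}, the required condensation of Bethe roots was proved \cite{Koz18}, and the correlation length and the N\'eel order were treated in the whole massive regime \cite{DGHMT21, ADW20}. For higher rank we know of no proof of the gap, of the number of ground states or of the trace formula in the whole massive regime.

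In the present paper we prove these statements. We use only one property of the massive regime: the $R$-operator is unitary and \emph{periodic} for real rapidity. The results are as follows.
\begin{itemize}
\item Every chain defined by such an $R$-operator has a spectral gap in each of its periodic ground states (Theorem \ref{t:gap}).
\item In a family of such chains which reaches a crystal limit, the periodic ground states are the images of the classical ones under a quasi-local automorphism (Theorem \ref{t:gs}).
\item For the vector representation of $\uqlsln$ and all $0 < q < 1$, the pure periodic ground states are the $n$ states defined by the traces of vertex operators (Theorem \ref{t:cf}).
\end{itemize}
The first two theorems cover the chains built from the fundamental modules of all untwisted types and from all Kirillov--Reshetikhin modules of classical types. They also cover the XYZ chain whenever one coupling exceeds the other two in absolute value.

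The method is to derive functional relations directly for the infinite chain, where the transfer operators become automorphisms of the algebra of observables. The average of their logarithmic derivative over a period of the rapidity has integer spectrum. We show that this average is comparable with the Hamiltonian, because the logarithmic derivative measures a flux of energy and energy moves with finite velocity.

Several ingredients are borrowed. The use of integrality to continue from the crystal limit is Baxter's idea for corner transfer matrices \cite[chapter 13]{Bax82}. The lattice boost operator is due to Tetel'man \cite{Tet82}, see also \cite{Tha86}. Logarithmic derivatives of transfer matrices were shown to be quasi-local in the Hilbert--Schmidt norm in \cite{IMP15}, whereas we need the operator norm. Lieb--Robinson bounds were used to estimate energy currents in \cite{Doy15}. Our automorphisms are analogues of the spectral flow of \cite{HW05, BMNS12}, with the generator familiar from perturbation theory around an integer spectrum \cite{ADHH17}.

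Throughout, $V$ is a finite dimensional Hilbert space with an orthonormal basis $\{v_a\}$ and matrix units $E_{ab}$. We denote by $\calA$ the $C^*$-algebra $\bigotimes_{x \in \bbZ} \End(V)$, by $\calA_I$ the subalgebra of the sites in $I \subset \bbZ$, by $\tr$ the tracial state, and by $\tau$ the shift to the right. For $f \in \calA$ we write $f_x = \tau^x(f)$. The letter $C$ stands for constants whose values may change. We also use the notation $(a; p)_\infty = \prod_{k \ge 0} (1 - a p^k)$.

\section{Integrability objects}

\subsection{Flows and ground states}

We call $f \in \calA$ \emph{localized} if
\begin{equation*}
\dist(f, \calA_{[-r, r]}) \le C \rme^{- \mu r}, \qquad r \ge 0,
\end{equation*}
for some $C, \mu > 0$. A localized $f$ defines a derivation of the algebra of localized elements,
\begin{equation*}
\delta_f(A) = \rmi \sum_{x \in \bbZ} [f_x, A].
\end{equation*}
We need two standard facts.

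The first is the Lieb--Robinson theory \cite{LR72, NSY19}. Let $f(s)$ be a bounded, piecewise continuous family of self-adjoint elements, localized with common constants. Each of the equations $\partial_s \alpha_s = \alpha_s \delta_{f(s)}$ and $\partial_s \alpha_s = \delta_{f(s)} \alpha_s$, with $\alpha_0 = \id$, has a unique solution by automorphisms of $\calA$. It is the limit of the finite volume evolutions, commutes with $\tau$ and preserves localized elements. Its derivatives with respect to parameters are given by Duhamel's formula. There is a velocity $w$, depending only on the bound and the constants of the family, such that for every localized $A$
\begin{equation}
\dist \bigl( \alpha_s(A), \calA_{[- w |s| - r, \, w |s| + r]} \bigr) \le C_A \rme^{- \mu_A r}. \label{lr}
\end{equation}
We call such automorphisms \emph{quasi-local}. They satisfy $\alpha \delta_f \alpha^{-1} = \delta_{\alpha(f)}$. Note also that $[\delta_f, \delta_g] = \delta_{\delta_f(g)}$.

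The second fact concerns ground states. A state $\omega$ is a \emph{ground state} of a self-adjoint localized $f$ if $- \rmi \, \omega(A^* \delta_f(A)) \ge 0$ for all local, and hence for all localized, $A$. In the GNS representation of such a state the flow $\exp(s \delta_f)$ is generated by a non-negative operator which annihilates the cyclic vector. A state $\sigma$ is \emph{periodic} if it is invariant under some power of $\tau$. We then denote by $\langle f \rangle_\sigma$ the average of $\sigma(f_x)$ over a period. A periodic state is a ground state of $f$ if and only if it minimizes $\langle f \rangle_\sigma$ among periodic states, see \cite{BKR78} and \cite[Theorem 6.2.58]{BR97}.

\begin{lemma} \label{l:zero}
If $f$ is localized and $\delta_f = 0$, then $\langle f \rangle_\sigma = \tr(f)$ for every periodic state $\sigma$.
\end{lemma}

\begin{proof}
Put $F = \sum_{x = 1}^L f_x$. For a unitary $u \in \calA_{[1, L]}$ we have $[F, u] = - \sum_{x \notin [1, L]} [f_x, u]$, and the norm of the right hand side is bounded independently of $L$ and $u$. The average of $u F u^*$ over all such $u$ is therefore at a bounded distance from $F$. Since $f$ is localized, this average is also at a bounded distance from $L \tr(f)$. Apply $\sigma$ and divide by $L$.
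\end{proof}

\subsection{\texorpdfstring{$R$-operators}{R-operators}}

A \emph{periodic $R$-operator} is a smooth function $R(\theta)$ of a real rapidity $\theta$, with values in the unitary operators on $V \otimes V$, such that
\begin{gather}
R(0) = 1, \qquad R(\theta + 2 \pi) = R(\theta), \notag \\
R_x(\theta) R_{x + 1}(\theta + \phi) R_x(\phi) = R_{x + 1}(\phi) R_x(\theta + \phi) R_{x + 1}(\theta). \label{ybe}
\end{gather}
Here $R_x$ acts on the sites $x$ and $x + 1$. We put
\begin{equation*}
\ell(\theta) = - \rmi R(\theta)^* R'(\theta), \qquad h = \ell(0).
\end{equation*}
The spin chain associated with $R$ has the Hamiltonian $\sum_x h_x$. The substitution $\theta \to - \theta$ changes its sign, so the ferromagnetic and antiferromagnetic cases are both included. Differentiating (\ref{ybe}) at $\phi = 0$, we obtain the Sutherland equation in the form
\begin{equation}
\ell_{x + 1} - R_{x + 1}^* \ell_x R_{x + 1} = (R_x R_{x + 1})^* h_{x + 1} R_x R_{x + 1} - h_x, \label{suth}
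\end{equation}
where $R$ and $\ell$ are taken at $\theta$.

We call $R$ \emph{diagonal} if
\begin{equation}
R(\theta) \, v_a \otimes v_b = \rme^{\rmi \theta \varepsilon(a, b)} \, v_a \otimes v_b \label{diag}
\end{equation}
with integers $\varepsilon(a, b)$. A \emph{family} is a periodic $R$-operator which depends smoothly on a parameter $t \in [0, 1]$, jointly with $\theta$. Finite concatenations of families are allowed.

Our main example is the $R$-operator of the vector representation of $\uqlsln$ \cite{Jim86}. Let $V = \bbC^n$ and $0 \le q < 1$, and let $\Pi$ be the orthogonal projector onto the span of the vectors $v_a \otimes v_b - q \, v_b \otimes v_a$ with $a < b$. Then
\begin{equation}
R = 1 - \Pi + \frac{z - q^2}{1 - q^2 z} \, \Pi, \qquad z = \rme^{- \rmi \theta}, \qquad h = - \frac{1 + q^2}{1 - q^2} \, \Pi. \label{rsln}
\end{equation}
For $n = 2$ this gives the antiferromagnetic XXZ chain with $\Delta = (q + q^{-1})/2$, and for $n = 3$ the fundamental chain of the quantum group considered in \cite{BGKNR14}. At $q = 0$ the operator is diagonal, with $\varepsilon(a, b) = -1$ for $a < b$ and $\varepsilon(a, b) = 0$ otherwise. Further examples are described in appendix \ref{a:ex}.

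\subsection{Monodromy operators and transfer automorphisms}

For $a \le b$ define the monodromy operator
\begin{equation*}
S_{a, b}(\theta) = R_a(\theta) R_{a + 1}(\theta) \cdots R_b(\theta),
\end{equation*}
and put $S_{b + 1, b} = 1$. It carries the auxiliary space through the chain. The next lemma, proved in appendix \ref{a:loc}, says that the auxiliary space forgets its initial state. The estimate holds in the operator norm and without any smallness assumption.

\begin{lemma} \label{l:loc}
There are $C, \mu > 0$ such that for all $\theta$, all $a \le b$ and all $A \in \calA_{(-\infty, a]}$
\begin{equation*}
\dist \bigl( S_{a, b}^* A S_{a, b}, \, \calA_{(-\infty, b]} \bigr) \le C \rme^{- \mu (b - a)} \|A\|.
\end{equation*}
The constants can be chosen uniformly in a family.
\end{lemma}

Since $R_{b + 1}$ commutes with $\calA_{(-\infty, b]}$, the lemma implies that $S_{a, b}^* A S_{a, b}$ converges exponentially fast as $b \to \infty$. In particular,
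\begin{equation*}
h_x(\theta) = \lim_{b \to \infty} S_{x + 1, b}(\theta)^* \, \ell_x(\theta) \, S_{x + 1, b}(\theta) \in \calA_{[x, \infty)}
\end{equation*}
is the translate of a self-adjoint element $h(\theta)$, localized uniformly in $\theta$, and $h(0) = h$. In a family, any derivative of the $b$th increment of this sequence with respect to $t$ and $\theta$ grows at most polynomially in $b$. Interpolating between this bound and the exponential bound for the increment itself, we see that the derivatives of $h(\theta)$ exist and are uniformly localized too.

We have
\begin{equation}
- \rmi S_{a, b}^* S_{a, b}' = \sum_{x = a}^b S_{x + 1, b}^* \, \ell_x \, S_{x + 1, b}. \label{logd}
\end{equation}
The right hand side is the finite volume Hamiltonian of the interaction formed by the increments just mentioned. Hence the limit
\begin{equation*}
\gamma_\theta(A) = \lim_{a \to - \infty, \ b \to \infty} S_{a, b}(\theta)^* A S_{a, b}(\theta)
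\end{equation*}
exists for all $A \in \calA$ and defines a quasi-local automorphism, with
\begin{equation}
\partial_\theta \gamma_\theta = - \delta_{h(\theta)} \gamma_\theta, \qquad \gamma_0 = \gamma_{2 \pi} = \id. \label{gam}
\end{equation}
We call $\gamma_\theta$ the \emph{transfer automorphism}. Up to a shift, it replaces the conjugation by the transfer operator of a finite chain. The order of the factors in $S_{a, b}$ gives
\begin{equation}
\gamma_\theta(\calA_{[x, \infty)}) \subset \calA_{[x - 1, \infty)}. \label{chir}
\end{equation}

\section{Functional relations}

\subsection{Commutativity}

The operator $S_{a + 1, b + 1}(\theta) S_{a, b}(\phi)$ is the ordered product of the pairs $R_{x + 1}(\theta) R_x(\phi)$. Applying (\ref{ybe}) to these pairs in turn, we obtain
\begin{equation*}
R_a(\theta - \phi) \, S_{a + 1, b + 1}(\theta) S_{a, b}(\phi) = S_{a + 1, b + 1}(\phi) S_{a, b}(\theta) \, R_{b + 1}(\theta - \phi).
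\end{equation*}
The conjugations by $R_a$ and $R_{b + 1}$ tend pointwise to the identity as $a \to - \infty$ and $b \to \infty$. Thus
\begin{equation}
\gamma_\theta \gamma_\phi = \gamma_\phi \gamma_\theta. \label{comm}
\end{equation}
By (\ref{gam}), $\gamma_\phi$ commutes with $\delta_{h(\theta)}$, so $\gamma_\phi(h(\theta)) - h(\theta)$ defines the zero derivation. The trace of this element is zero, and Lemma \ref{l:zero} gives the conservation law
\begin{equation}
\langle \gamma_\phi(h(\theta)) \rangle_\sigma = \langle h(\theta) \rangle_\sigma \label{cons}
\end{equation}
for every periodic state $\sigma$.

\subsection{Energy balance}

Conjugate (\ref{suth}) by $S_{x + 2, b}$ and let $b \to \infty$. The result is
\begin{equation*}
h_{x + 1}(\theta) - h_x(\theta) = \gamma_\theta(h_{x + 1}) - h_x.
\end{equation*}
In terms of $\chi = h(\theta) - h$ it takes the form of a continuity equation,
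\begin{equation}
\gamma_\theta(h_x) - h_x = \chi_x - \chi_{x - 1}. \label{bal}
\end{equation}
So $\chi$ is the flux of energy produced by one application of $\gamma_\theta$.

\subsection{Periodicity}

Define the \emph{number density}
\begin{equation*}
\nu = \frac{1}{2 \pi} \int_0^{2 \pi} h(\theta) \, \rmd \theta.
\end{equation*}
Put $F(\theta) = \int_0^\theta h(\phi) \, \rmd \phi$. Every $\gamma_\phi$ commutes with $\delta_{F(\theta)}$, and therefore with the flow $\exp(s \delta_{F(\theta)})$. Differentiating with respect to $\phi$, we see that this flow commutes with every $\delta_{h(\phi)}$. Duhamel's formula now gives
\begin{equation*}
\partial_\theta \exp(\delta_{F(\theta)}) = \exp(\delta_{F(\theta)}) \, \delta_{h(\theta)}.
\end{equation*}
By (\ref{gam}), the product $\exp(\delta_{F(\theta)}) \gamma_\theta$ does not depend on $\theta$. Taking $\theta = 2 \pi$, we come to the relation
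\begin{equation}
\exp(2 \pi \delta_\nu) = \id. \label{per}
\end{equation}

\subsection{Dependence on the deformation parameter}

Relation (\ref{per}) makes the number density rigid. Let $\nu^t$ be the number density of a family.

\begin{proposition} \label{p:rig}
There are quasi-local automorphisms $\alpha_t$ such that $\alpha_t \delta_{\nu^t} \alpha_t^{-1} = \delta_{\nu^0}$.
\end{proposition}

\begin{proof}
Write $\eta_s = \exp(s \delta_{\nu^t})$ and $\dot \nu = \partial_t \nu^t$, and put
\begin{equation*}
f = \frac{1}{2 \pi} \int_0^{2 \pi} \eta_s(\dot \nu) \, \rmd s, \qquad g = \frac{1}{2 \pi} \int_0^{2 \pi} s \, \eta_s(\dot \nu) \, \rmd s.
\end{equation*}
These elements are self-adjoint and localized uniformly in $t$. The derivative of (\ref{per}) with respect to $t$ says that $\delta_f = 0$. Integration by parts and (\ref{per}) give $\delta_{\nu^t}(g) = \dot \nu - f$. Hence $[\delta_{\nu^t}, \delta_g] = \delta_{\dot \nu}$. If $\partial_t \alpha_t = \alpha_t \delta_g$ and $\alpha_0 = \id$, then
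\begin{equation*}
\partial_t (\alpha_t \delta_{\nu^t} \alpha_t^{-1}) = \alpha_t \bigl( [\delta_g, \delta_{\nu^t}] + \delta_{\dot \nu} \bigr) \alpha_t^{-1} = 0. \qedhere
\end{equation*}
\end{proof}

\section{Spin chain}

\subsection{Energy and number density}

Let $w \ge 1$ be a velocity for which (\ref{lr}) holds for all evolutions whose generator at each moment is one of the elements $\pm h(\theta)$. Put
\begin{equation*}
m = (1 + \pi w / 2)^{-1}, \qquad M = 2 \pi w.
\end{equation*}

\begin{proposition} \label{p:comp}
Let $\omega$ be a periodic ground state of $h$ and $\sigma$ any periodic state. Write $\Delta f = \langle f \rangle_\sigma - \langle f \rangle_\omega$. Then
\begin{equation}
m \, \Delta \nu \le \Delta h \le M \Delta \nu. \label{comp}
\end{equation}
\end{proposition}

\begin{proof}
Averaging over a period, we can assume that both states are invariant under $\tau$. Put $e_0 = \omega(h)$. For every finite interval $I$ we have the operator inequality
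\begin{equation}
\sum_{x \in I} h_x \ge |I| \, e_0 - 2 \|h\|. \label{low}
\end{equation}
Indeed, otherwise the periodic repetition of a lowest eigenvector of the left hand side would have mean energy less than $e_0$.

Fix $\theta \in [- \pi, \pi]$ and write $\gamma = \gamma_\theta$. The power $\gamma^s$ is an evolution of total time $s |\theta|$. Put
\begin{equation*}
w_+ = w |\theta|, \qquad w_- = \min(1, w |\theta|).
\end{equation*}
By (\ref{lr}) and (\ref{chir}), the distance of $\gamma^s(\chi_x)$ from $\calA_{[x - w_- s - r, \, x + w_+ s + r]}$ is at most $C \rme^{- \mu r}$, uniformly in $s \ge 0$.

For a large integer $k$ put
\begin{equation*}
x_- = - \lceil w_+ k + \sqrt k \, \rceil, \qquad x_+ = \lceil w_- k + \sqrt k \, \rceil, \qquad E = \sum_{x_- < x \le x_+} h_x.
\end{equation*}
Summing and iterating (\ref{bal}), we obtain
\begin{equation}
\gamma^k(E) = E + \sum_{s = 0}^{k - 1} \gamma^s(\chi_{x_+}) - \sum_{s = 0}^{k - 1} \gamma^s(\chi_{x_-}). \label{sum}
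\end{equation}
Let $\sigma_-$ and $\sigma_+$ be $\tau$-invariant states. We evaluate (\ref{sum}) in the product of the restriction of $\sigma_-$ to $\calA_{(-\infty, 0]}$ and the restriction of $\sigma_+$ to $\calA_{[1, \infty)}$. Up to errors of order $\rme^{- \mu \sqrt k}$, the terms of the first sum belong to the right half of the chain, and those of the second sum to the left half. By (\ref{cons}) their values are $\sigma_+(\chi)$ and $\sigma_-(\chi)$. The value of $E$ is $k w_+ \sigma_-(h) + k w_- \sigma_+(h) + O(\sqrt k)$. By (\ref{low}), the value of the left hand side is at least $k (w_+ + w_-) e_0 - O(\sqrt k)$. Dividing by $k$, we find in the limit
\begin{equation*}
w_+ (\sigma_-(h) - e_0) + w_- (\sigma_+(h) - e_0) + \sigma_+(\chi) - \sigma_-(\chi) \ge 0.
\end{equation*}
The two choices $(\sigma_-, \sigma_+) = (\omega, \sigma)$ and $(\sigma, \omega)$ give $- w_- \Delta h \le \Delta \chi \le w_+ \Delta h$, that is,
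\begin{equation*}
(1 - w_-) \, \Delta h \le \Delta h(\theta) \le (1 + w_+) \, \Delta h.
\end{equation*}
The averages of $1 - w_-$ and $1 + w_+$ over $[- \pi, \pi]$ are $1/M$ and $1/m$.
\end{proof}

Since $\Delta h \ge 0$, the proposition shows that $h$ and $\nu$ have the same periodic ground states. It also shows that each of these states is a ground state of $h - m \nu$ and of $M \nu - h$.

\subsection{Mass gap}

Let $\omega$ be a periodic ground state of $h$, with GNS representation $\pi$ and cyclic vector $\Omega$. Let $\mathbf H$ and $\mathbf N$ be the non-negative generators of the flows of $h$ and $\nu$ in this representation. By (\ref{per}) we have $\exp(2 \pi \rmi \mathbf N) = 1$, so the spectrum of $\mathbf N$ consists of non-negative integers.

The vectors $\pi(A) \Omega$ with localized $A$ form a dense subspace which lies in the domains of both generators and is invariant under both groups. It is therefore a core for both. On this core the ground state conditions for $h - m \nu$ and $M \nu - h$ read
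\begin{equation}
m \mathbf N \le \mathbf H \le M \mathbf N. \label{hn}
\end{equation}
Thus the two quadratic forms have the same domain, and $\ker \mathbf H = \ker \mathbf N$. On the orthogonal complement of this kernel $\mathbf H \ge m \mathbf N \ge m$. We have proved our first result.

\begin{theorem} \label{t:gap}
For every periodic $R$-operator there is $m > 0$ such that, in every periodic ground state of the corresponding chain, the Hamiltonian $\mathbf H$ has no spectrum in the interval $(0, m)$.
\end{theorem}

\subsection{Ground states}

Consider a family which is diagonal at $t = 0$. In the diagonal case all the operators $R_x$ and $\ell_x$ commute, so that
\begin{equation*}
\nu^0 = \sum_{a, b} \varepsilon(a, b) \, E_{aa} \otimes E_{bb}.
\end{equation*}
Regard $\varepsilon$ as a weight on the edges of the complete directed graph with loops whose vertices are the basis vectors. Call a cycle \emph{minimal} if its mean weight is the least possible. Let $\Sigma$ be the set of all sequences $(p_x)_{x \in \bbZ}$ such that every edge $(p_x, p_{x + 1})$ lies on a minimal cycle. For $p \in \Sigma$ let $\omega^p$ be the product state defined by the vectors $v_{p_x}$.

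\begin{theorem} \label{t:gs}
Let a family of periodic $R$-operators be diagonal at $t = 0$, and let $\alpha_t$ be the automorphisms of Proposition \ref{p:rig}. The periodic ground states of the chain with parameter $t$ are exactly the states $\omega \circ \alpha_t$, where $\omega$ is a periodic state whose restriction to the diagonal subalgebra is a measure supported on $\Sigma$.

If $\Sigma$ is finite, they are the convex combinations of the pure states $\omega^p \circ \alpha_t$, $p \in \Sigma$. In each of these pure states correlations decay exponentially, and $0$ is a simple isolated eigenvalue of $\mathbf H$.
\end{theorem}

\begin{proof}
By Propositions \ref{p:comp} and \ref{p:rig}, the periodic ground states at $t$ are the states $\omega \circ \alpha_t$ with $\omega$ a periodic ground state of $\nu^0$. The averaged two-site distribution of a periodic state is a circulation on the graph, hence a non-negative combination of cycles. It minimizes the mean weight if and only if all these cycles are minimal. A cycle made of edges of minimal cycles is itself minimal, because its complement in a suitable sum of minimal cycles is again a circulation. This proves the first statement.

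If $\Sigma$ is finite, its elements are periodic. Let $A$ be local, and let $P_p$ be the projector onto the restriction of $p$ to an interval which contains the support of $A$ and a common period outside it. Then $\sum_p \omega(P_p) = 1$ and $P_p A P_{p'} = \delta_{p p'} \, \omega^p(A) P_p$. Hence $\omega$ is a convex combination of the states $\omega^p$.

The decay of correlations follows from (\ref{lr}). By Proposition \ref{p:rig}, the operator $\mathbf N$ of the state $\omega^p \circ \alpha_t$ is unitarily equivalent to that of $\omega^p$ at $t = 0$. The latter is diagonal in the basis of sequences differing from $p$ at finitely many sites, and its eigenvalues are their excess weights. A sequence with zero excess can be closed up along $p$ to a closed walk of minimal mean weight. It therefore belongs to $\Sigma$ and coincides with $p$. So $\ker \mathbf H = \ker \mathbf N$ is one dimensional, and Theorem \ref{t:gap} completes the proof.
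\end{proof}

For the $R$-operator (\ref{rsln}), a cycle of length $L$ has at least $L / n$ edges which are not ascents. Equality holds only for repetitions of $1, 2, \ldots, n$. Together with appendix \ref{a:ex} this gives the following statement.

\begin{corollary} \label{c:ex}
For every $0 < q < 1$ the chain {\rm(\ref{rsln})} has exactly $n$ pure periodic ground states, and $\tau$ permutes them cyclically. The XYZ chain with $|J_z| > \max(|J_x|, |J_y|)$ has exactly two. In all these states the Hamiltonian has a unique ground state vector and a gap.
\end{corollary}

\section{Correlation functions}

\subsection{Vertex operators}

From now on $R$ is the operator (\ref{rsln}) with $0 < q < 1$, regarded as a function of $z$. Let $U$ be the central extension of $\uqlsln$, with generators $e_i$, $f_i$, $k_i^{\pm 1}$, $i \in \bbZ / n \bbZ$. We use the comultiplication of \cite{JM95} and a compatible involution,
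\begin{gather*}
\Delta(e_i) = e_i \otimes 1 + k_i \otimes e_i, \qquad \Delta(f_i) = f_i \otimes k_i^{-1} + 1 \otimes f_i, \qquad \Delta(k_i) = k_i \otimes k_i, \\
e_i^* = q^{-1} f_i k_i, \qquad k_i^* = k_i.
\end{gather*}
The module $V_z$ is $\bbC^n$ with the action
\begin{equation*}
e_i = z^{\delta_{i 0}} E_{i, i + 1}, \qquad f_i = z^{- \delta_{i 0}} E_{i + 1, i}, \qquad k_i = q^{E_{ii} - E_{i + 1, i + 1}},
\end{equation*}
where the indices are taken modulo $n$. It is unitary for $|z| = 1$, and we identify $V$ with $V_1$. The operator $R(z_1 / z_2)$ intertwines $V_{z_1} \otimes V_{z_2}$ with $V_{z_2} \otimes V_{z_1}$.

Let $V(\Lambda_j)$ be the integrable module of level one with highest weight $\Lambda_j$ and highest vector $u_j$. It is unitary, and we denote its completion by $\calH_j$. Let $d$ and $D$ be the homogeneous and the principal degree. On a vector $f_{i_1} \cdots f_{i_N} u_j$ the first counts the factors $f_0$, and the second is equal to $N$. Put
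\begin{equation*}
\varrho_j = q^{2 D} / \Tr_{\calH_j} q^{2 D}, \qquad \text{where} \qquad \Tr_{\calH_j} q^{2 D} = \frac{(q^{2 n}; q^{2 n})_\infty}{(q^2; q^2)_\infty}.
\end{equation*}

We take two facts from the algebraic theory. First, there is a unique intertwiner $\Phi$ from $V(\Lambda_j)$ to $\prod_N V(\Lambda_{j - 1})_N \otimes V$, the product being over the principal degree, such that $\Phi u_j$ has the leading term $u_{j - 1} \otimes v_j$ \cite{DJO93}. This is the vertex operator of type I. Second, the two-point function of $\Phi$ and its dual converges at the point where the inversion relation is taken \cite{DO94, Koy94, JM95}. In terms of the homogeneous components of $\Phi u_j$ this statement reads
\begin{equation}
\sum_N \| (\Phi u_j)_N \|^2 = \frac{(q^{2 n}; q^{2 n})_\infty}{(q^2; q^{2 n})_\infty} < \infty. \label{two}
\end{equation}
We use only the finiteness of this sum, and rescale $\Phi$ so that $\|\Phi u_j\| = 1$. For $|z| = 1$ the operator $\Phi_z = (z^d \otimes 1) \Phi z^{-d}$ is an intertwiner with $V_z$ in place of $V$.

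The next proposition is the Hilbert space form of the usual relations for vertex operators. It is proved in appendix \ref{a:vo}.

\begin{proposition} \label{p:vo}
The operator $\Phi$ extends to a unitary operator $\calH_j \to \calH_{j - 1} \otimes V$. For $|z| = 1$ there is a number $c$ of modulus one such that
\begin{equation}
R(z) (\Phi_z \otimes 1) \Phi = c \, (\Phi \otimes 1) \Phi_z. \label{zf}
\end{equation}
Moreover,
\begin{equation}
\Tr_V (\Phi \varrho_j \Phi^*) = \varrho_{j - 1}. \label{stat}
\end{equation}
\end{proposition}

Let $\Phi^{(L)} \colon \calH_j \to \calH_{j - L} \otimes V^{\otimes L}$ be the $L$th iterate of $\Phi$, and identify the factors $V$ with the sites $- L + 1, \ldots, 0$. The formula
\begin{equation*}
\pi_j(A) = \Phi^{(L) *} (1 \otimes A) \, \Phi^{(L)}, \qquad A \in \calA_{(-L, 0]},
\end{equation*}
defines a representation of $\calA_- = \calA_{(-\infty, 0]}$ on $\calH_j$. Put $\omega_j(A) = \Tr(\varrho_j \pi_j(A))$. Equation (\ref{stat}) gives $\omega_j \circ \tau^{-1} = \omega_{j - 1}$ on $\calA_-$. Therefore $\omega_j$ extends uniquely to a state of $\calA$ invariant under $\tau^n$. We now identify this state.

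\subsection{Boost operator}

Let $K$ be the formal sum $\sum_{x < 0} |x| \, h_x$. We claim that for local $A \in \calA_-$ and $z = \rme^{- \rmi \theta}$
\begin{equation}
z^d \pi_j(A) z^{-d} \in \pi_j(\calA_-), \qquad z^d \pi_j(A) z^{-d} = \pi_j(A - \rmi \theta [K, A]) + O(\theta^2), \label{boost}
\end{equation}
with the remainder estimated in norm.

Let $\pi_j^z$ be the representation of $\calA_-$ obtained by using $\Phi_z$ instead of $\Phi$ at the site $0$ only. Take a local $B \in \calA_-$ and a large integer $L$, and move $\Phi_z$ through $L$ copies of $\Phi$ by (\ref{zf}). This gives
\begin{equation*}
\pi_j^z(B) = \Psi^* (1 \otimes S^* B S) \Psi, \qquad S = R_{-1}(z) \cdots R_{-L}(z), \qquad \Psi = (\Phi_z \otimes 1) \Phi^{(L)}.
\end{equation*}
For $B' \in \calA_{(-L, 0]}$ we have $\Psi^* (1 \otimes B') \Psi = \pi_j(B')$. Equation (\ref{ybe}) is invariant under the reflection of the chain, so the reflected Lemma \ref{l:loc} shows that the distance of $S^* B S$ from $\calA_{(-L, 0]}$ tends to zero as $L \to \infty$. Hence $\pi_j^z(B) \in \pi_j(\calA_-)$. Expanding $S$ at a fixed large $L$, we also obtain
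\begin{equation*}
\pi_j^z(B) = \pi_j \Bigl( B - \rmi \theta \sum_{x < 0} [h_x, B] \Bigr) + O(\theta^2).
\end{equation*}
Now write $A$ as a sum of terms $\tau^{-1}(A') \otimes E_{ab}$, with $E_{ab}$ at the site $0$, and use the identity
\begin{equation*}
z^d \pi_j(\tau^{-1}(A') \otimes E_{ab}) z^{-d} = \Phi_z^* \bigl( z^d \pi_{j - 1}(A') z^{-d} \otimes E_{ab} \bigr) \Phi_z.
\end{equation*}
Since $K = \tau^{-1}(K) + \sum_{x < 0} h_x$, both statements of (\ref{boost}) follow by induction on the length of the support.

By (\ref{boost}), $\pi_j(A)$ preserves the domain of $d$, and $[d, \pi_j(A)] = \pi_j([K, A])$. As $d \ge 0$, we have
\begin{equation*}
0 \le \Tr \bigl( \varrho_j \pi_j(A)^* d \, \pi_j(A) \bigr) = \Tr \bigl( \varrho_j \pi_j(A^* A) d \bigr) + \omega_j(A^* [K, A]).
\end{equation*}
The first term on the right has modulus at most $\|A\|^2 \Tr(\varrho_j d) < \infty$. Let $A$ be supported in $x < 0$, and replace it by $\tau^{- k n}(A)$. The second term then changes by $k n \sum_x \omega_j(A^* [h_x, A])$. Letting $k \to \infty$, we conclude that this sum is non-negative. By periodicity the same is true for every local $A$. Thus $\omega_j$ is a ground state of $h$.

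\subsection{Irreducibility}

The algebra $\pi_j(\calA_-)$ is normalized by $z^d$, according to (\ref{boost}), and by the imaginary powers of the $k_i$. Therefore the closure $\calM$ of $\pi_j(\calA_-) u_j$ is the orthogonal sum of its intersections with the weight spaces. We show that $\calM = \calH_j$. The manipulations with unbounded generators below are justified in appendix \ref{a:vo}.

Put $\xi = \Phi u_j$ and $P_a = \|(1 \otimes E_{aa}) \xi\|^2$. Using $f_i^* = q k_i^{-1} e_i$ and $\Delta(e_i) \xi = 0$, we find
\begin{equation*}
\langle f_i u_j, \pi_j(E_{i + 1, i}) u_j \rangle = q \, \langle \xi, (1 \otimes k_i^{-1} [e_i, f_i]) \xi \rangle = P_i - q^2 P_{i + 1}.
\end{equation*}
For $i \ne j$ this expression vanishes, because $f_i u_j = 0$. It cannot vanish for all $i$, since $q^{2 n} \ne 1$ and $\xi \ne 0$. Hence $f_j u_j$ is not orthogonal to $\calM$. Its weight space is one dimensional, so $f_i u_j \in \calM$ for all $i$.

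Let $A \in \End(V^{\otimes L})$ have a definite weight, so that $k_i^{-1} A = c A k_i^{-1}$ for a number $c$. The form of $\Delta(f_i)$ gives
\begin{equation*}
f_i \pi_j(A) u_j = c \, \pi_j(A) f_i u_j + \pi_j(f_i A - c A f_i) u_j \in \calM,
\end{equation*}
where in the last term $f_i$ acts on $V^{\otimes L}$. It follows that $\calM^\perp \cap V(\Lambda_j)$ is stable under all $e_i$. If this space were nonzero it would contain $u_j$, which is impossible. So $u_j$ is cyclic.

The commutant of $\pi_j(\calA_-)$ is normalized by $\rme^{\rmi s D}$, and we can expand its elements in components homogeneous in $D$. A component of negative degree annihilates $u_j$, and so it vanishes. Taking adjoints, we exclude the components of positive degree. A component of degree zero multiplies $u_j$ by a number, and so it is a scalar. Thus $\pi_j$ is irreducible.

\subsection{Trace formula}

By Theorem \ref{t:gs}, $\omega_j = \sum_{p \in \Sigma} c_p \, \omega^p \circ \alpha$, where $\alpha$ is the automorphism for the given $q$. Fix $p$, and let $B = \alpha^{-1}(E_{p_0 p_0})$ with the matrix unit at the site $0$. Then
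\begin{equation*}
\omega_j(B) = \omega_j(B \, \tau^{- k n}(B)) = c_p
\end{equation*}
for all $k$. On the other hand, for a local $A \in \calA_-$ the weak limit points of $\pi_j(\tau^{- k n}(A))$ belong to the commutant and are scalars. Hence $\omega_j(A \, \tau^{- k n}(A)) \to \omega_j(A)^2$. By periodicity and approximation this holds for all $A \in \calA$. Therefore $c_p = c_p^2$, and $\omega_j$ is one of the $n$ pure ground states. Its translates give the others.

Writing $\Phi u = \sum_a \Phi_a u \otimes v_a$, we arrive at the following result.

\begin{theorem} \label{t:cf}
For all $n \ge 2$ and $0 < q < 1$, the pure periodic ground states of the chain {\rm(\ref{rsln})} are the states $\omega_j$, $j \in \bbZ / n \bbZ$. Their correlation functions on the sites $- L + 1, \ldots, 0$ are
\begin{equation*}
\omega_j(E_{a_1 b_1} \otimes \cdots \otimes E_{a_L b_L}) = \frac{\Tr_{\calH_j} \bigl( q^{2 D} \, \Phi_{a_L}^* \cdots \Phi_{a_1}^* \Phi_{b_1} \cdots \Phi_{b_L} \bigr)}{\Tr_{\calH_j} q^{2 D}}.
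\end{equation*}
The observables of the half-infinite chain act irreducibly on the completion of $V(\Lambda_j)$, and the reduced density operator of the half-infinite chain is proportional to $q^{2 D}$.
\end{theorem}

In particular, the only $\tau$-invariant ground state is $\bar \omega = n^{-1} \sum_j \omega_j$. Consider translation invariant ground states of closed chains of growing length, or thermal states of the infinite chain at temperatures tending to zero. In both cases every limit point is $\tau$-invariant and has minimal mean energy. Hence in both cases all correlation functions converge to those of $\bar \omega$.

\section{Conclusions}

We proved that periodicity of a regular unitary $R$-operator in the rapidity forces a spectral gap, and that the periodic ground states do not change along a family except by quasi-local automorphisms. For the vector representation of $\uqlsln$ we identified the ground states with the traces of vertex operators. The traces evaluated in \cite{JMMN92, JM95, Koy94}, which include the staggered polarization, are thus expectation values in the actual ground states.

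Several questions remain open. Our constant $m$ is not sharp, and we have not derived the dispersion laws predicted in \cite{JKM73, BdVV83}. For this one should prove that the vertex operators of type II diagonalize $\mathbf H$. The gap is proved for the infinite chain, and we do not claim a uniform gap for finite chains. Ground states which are not periodic are not classified. Theorem \ref{t:cf} is proved only for the vector representation of $\uqlsln$, although the arguments of section 5 should extend to other perfect modules once the analogue of Proposition \ref{p:vo} is available.

The approach complements the Bethe ansatz. The universal functional relations of \cite{BGKNR14} hold for all values of $q$ under consideration there and describe each eigenvalue of a finite chain. Our relations (\ref{bal}) and (\ref{per}) contain much less information, but they hold for all states of the infinite chain at once. In the critical regime the $R$-operator is unitary on a non-compact line of rapidities. Relation (\ref{per}) then has no analogue, in agreement with the expected absence of a gap.

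\appendix

\section{Locality of monodromy operators} \label{a:loc}

Here we prove Lemma \ref{l:loc}. Expand $A$ in the matrix units of the site $a$. The coefficients have norm at most $\|A\|$ and commute with $S_{a, b}$. So it suffices to consider $S = S_{1, L}$, an operator $X$ of norm one at the site $1$, and $0 \le \theta \le 2 \pi$.

Put $\kappa_x = S_{x + 1, L}^* \ell_x S_{x + 1, L}$. Conjugating (\ref{suth}) by $S_{x + 2, L}$, we obtain
\begin{equation*}
\kappa_{x + 1} - \kappa_x = S^* h_{x + 1} S - h_x, \qquad 1 \le x < L.
\end{equation*}
Summation by parts in (\ref{logd}) gives
\begin{equation*}
- \rmi S^* S' = L \ell_L + \sum_{x = 1}^{L - 1} x \, h_x - S^* \Bigl( \sum_{x = 1}^{L - 1} x \, h_{x + 1} \Bigr) S.
\end{equation*}
The sum in brackets does not act on the site $1$. Therefore $X(\theta) = S^* X S$ satisfies the equation
\begin{equation}
X' = - \rmi \sum_{x = 1}^L [K_x(\theta), X], \label{evo}
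\end{equation}
where $K_x = x \, h_x$ for $x < L$ and $K_L = L \ell_L(\theta)$. This is a nearest neighbour evolution with $\|K_x\| \le J x$, where $J = \max_\theta \|\ell(\theta)\|$.

Consider it on a time interval of length $s$. Let $A$ have norm one and act on the sites $x \le r$. For $y \ge r$ let $A^{(y)}$ be the result of the evolution which keeps only the terms $K_x$ with $x < y$. It has norm one and acts on the sites $x \le y$. Put $\epsilon_y = \|A^{(y + 1)} - A^{(y)}\|$. By Duhamel's formula $\epsilon_y(s) \le \int_0^s \|[K_y, A^{(y)}]\|$. For $y > r$ the operator $K_y$ commutes with $A^{(y - 1)}$. Hence
\begin{equation*}
\epsilon_r(s) \le 2 J r s, \qquad \epsilon_y(s) \le 2 J y \int_0^s \epsilon_{y - 1},
\end{equation*}
and consequently
\begin{equation*}
\epsilon_y(s) \le \binom{y}{r - 1} (2 J s)^{y - r + 1}.
\end{equation*}
If $2 J s \le 1 / 16$ and $y \ge 2 r$, the right hand side is at most $2^{-y}$. Thus, in such a time, $A$ evolves to within $2^{1 - 2 r}$ of an operator of norm one on the sites $x \le 2 r$.

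Divide $[0, \theta]$ into $k = \lceil 64 \pi J \rceil + 1$ equal parts, assume that $L \ge 2^k$, and start with $r = \lfloor 2^{-k} L \rfloor$. The evolution is isometric, so the errors of the $k$ steps add. We find that $X(\theta)$ is within $k \, 2^{1 - 2 r}$ of an operator on the sites $x \le L$. This bound decays exponentially in $L$, with constants depending only on $J$. The lemma is proved.

\section{\texorpdfstring{More periodic $R$-operators}{More periodic R-operators}} \label{a:ex}

\subsection{XYZ chain}

We use Baxter's parametrization \cite[section 10.4]{Bax82}, with $\snh u = - \rmi \sn(\rmi u)$, modulus $0 \le k < 1$, quarter period $\mathsf K$ and $s = \snh \lambda \in (0, \infty)$. The operator
\begin{equation*}
\begin{pmatrix} a & 0 & 0 & d \\ 0 & c & b & 0 \\ 0 & b & c & 0 \\ d & 0 & 0 & a \end{pmatrix}, \qquad a = \snh(\lambda - u), \quad b = \snh u, \quad c = s, \quad d = k a b c,
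\end{equation*}
satisfies the Yang--Baxter equation. Put $u = \rmi y$ with $y = 2 \mathsf K \theta / \pi$. The eigenvalues are $s \pm \rmi \sn y$ and $a (1 \pm \rmi k s \sn y)$. By the addition theorem
\begin{equation*}
|a|^2 = \frac{s^2 + \sn^2 y}{1 + k^2 s^2 \sn^2 y}.
\end{equation*}
So, dividing by $(s^2 + \sn^2 y)^{1/2}$, we obtain a periodic $R$-operator. Up to a positive factor and an additive constant,
\begin{gather*}
h = J_x \, \sigma^x \otimes \sigma^x + J_y \, \sigma^y \otimes \sigma^y + J_z \, \sigma^z \otimes \sigma^z, \\
J_x = 1 + k s^2, \qquad J_y = 1 - k s^2, \qquad J_z = - \sqrt{(1 + s^2)(1 + k^2 s^2)}.
\end{gather*}
We have $J_x - J_y = 2 k s^2$ and $J_z^2 - J_x^2 = s^2 (1 - k)^2$. Hence every triple with $- J_z > J_x \ge J_y \ge 0$ and $J_x > 0$ occurs up to scale. One can reverse the overall sign, reverse any two signs by a rotation on a sublattice, and exchange $J_x$ with $J_y$. This gives all chains with $|J_z| > \max(|J_x|, |J_y|)$, except the diagonal one, which is the end point of the family below.

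Let first $k \to 0$ at fixed $s$, and then $\rme^{- \lambda} \to 0$. We obtain a family which ends at the diagonal operator with $\varepsilon(a, b) = - \delta_{ab}$. Here $\Sigma$ consists of the two constant sequences. For the opposite overall sign it consists of the two alternating ones.

\subsection{Kirillov--Reshetikhin modules}

Let $\mathfrak g$ be simple and $V$ a Kirillov--Reshetikhin module over $\uqlg$. Assume that $V$ has a polarization and a crystal pseudobase $B$, orthonormal at $q = 0$, and that $B \otimes B$ is connected. This is known for the fundamental modules of all types \cite{Kas02, Nak04} and for all Kirillov--Reshetikhin modules of classical types \cite{KKMMNN92b, OS08, Oka13}.

For each $0 < q < 1$ the simple module $V$ has the same dimension as for indeterminate $q$ \cite{Her06}. So the polarization, normalized on the highest vector, remains nondegenerate, and by continuity from $q = 0$ it is positive. We obtain a smooth bundle of Hilbert spaces over $[0, 1)$, and choose an orthonormal frame extending $B$.

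For $|z| = 1$ the module $V_z$ is unitary and $V_z \otimes V$ is simple. In fact, this tensor product can be reducible only if $z$ is a nonzero integer power of $q$ \cite{Cha02}. Therefore the intertwiner $R(z)$ which fixes the product of the highest vectors is unitary, equals $1$ at $z = 1$ and satisfies (\ref{ybe}). It is rational in $q$ and $z$, and its denominator in $z$ is a product of factors $1 - q^k z^{\pm 1}$ with $k > 0$. Being bounded for $|z| = 1$, it is smooth up to $q = 0$. The limit commutes with the Kashiwara operators. Since $B \otimes B$ is connected, the limit has the form (\ref{diag}), and $\varepsilon$ is, up to sign, the energy function of the crystal \cite{KKMMNN92a}. Thus Theorems \ref{t:gap} and \ref{t:gs} apply for all $0 < q < 1$.

\section{Vertex operators in Hilbert space} \label{a:vo}

Here we prove Proposition \ref{p:vo}.

\subsection{Domain}

Let $W$ be a tensor product of modules $V_z$ with $|z| = 1$, possibly empty. The algebra $U$ acts on $\prod_N V(\Lambda_j)_N \otimes W$, which contains $\calH_j \otimes W$. We call the elements of $V(\Lambda_j) \otimes W$ finite vectors. Let $\calD$ be the space of vectors $\xi$ which are finite sums of joint eigenvectors of the $k_i$, and for which $x \xi$ has finite norm for all $x \in U$. For $\xi \in \calD$ the vectors $(e_i \otimes 1) \xi$ and $(f_i \otimes 1) \xi$ also have finite norm, because the remaining terms of the comultiplication are bounded on each joint eigenspace. Summing over homogeneous components, we obtain
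\begin{equation}
\langle x \xi, \eta \rangle = \langle \xi, x^* \eta \rangle, \qquad \xi, \eta \in \calD, \quad x \in U. \label{adj}
\end{equation}
The space $\calD$ is stable under $1 \otimes \End(W)$.

For a weight vector $u \in V(\Lambda_j)$ the commutation relations give $\|f_i u\|^2 = c \|e_i u\|^2 + c' \|u\|^2$, where $c$ and $c'$ depend only on the eigenvalue of $k_i$. Consequently, if $\xi$ is a joint eigenvector of the $k_i$, and $\xi$ and $e_i \xi$ have finite norm, then so does $f_i \xi$. Starting from (\ref{two}), we see by induction on the degree that $\Phi$ maps $V(\Lambda_j)$ to $\calD$. By (\ref{adj}) the form $\langle \Phi u, \Phi u' \rangle$ is contravariant. Such a form on $V(\Lambda_j)$ is unique up to a factor, so $\Phi$ is an isometry.

Pairing with finite vectors shows that $\Phi^*$ commutes with $U$ on finite vectors, and so it maps them to $\calD$. Pairing once more and using (\ref{adj}), we find that $\Phi \otimes 1$ and $\Phi^* \otimes 1$ preserve the spaces $\calD$ and commute with $U$ on them.

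\subsection{Unitarity}

The form $\langle \Phi^* \xi, \Phi^* \eta \rangle$ on $V(\Lambda_{j - 1}) \otimes V$ is contravariant. This module is generated from $u_{j - 1} \otimes V$ by the $f_i$, and the $e_i$ preserve $u_{j - 1} \otimes V$. So a contravariant form is determined by its restriction to that subspace, which is diagonal in the basis $u_{j - 1} \otimes v_a$. For $i \ne j - 1$ the generators $e_i$ and $f_i$ act on this subspace as on $V$. Hence all $n$ diagonal entries are equal. It follows that the projector $\Phi \Phi^*$ is a scalar, and so it is equal to $1$.

\subsection{Exchange relation}

Both sides of (\ref{zf}), without the factor $c$, are isometric intertwiners from $V(\Lambda_j)$ to the completion of $V(\Lambda_{j - 2}) \otimes V_1 \otimes V_z$. Such an intertwiner is determined by the leading term $u_{j - 2} \otimes y$ of the image of $u_j$. Indeed, if the leading term vanished, the lowest nonzero component of this image would give a singular vector of positive degree in $V(\Lambda_{j - 2})$. By weight, $y$ lies in the span of $v_{j - 1} \otimes v_j$ and $v_j \otimes v_{j - 1}$. Since $f_{j - 1} u_{j - 2} = 0$, we also have $e_{j - 1} y = 0$. These conditions define a line, which proves (\ref{zf}).

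\subsection{Density operator}

Put $G = \Phi q^{2 D} \Phi^*$ and $F = \Tr_V G$. The operator $G$ commutes with $\Delta(k_i)$, and $G \Delta(e_i) = q^{-2} \Delta(e_i) G$ on finite vectors. Taking the trace over $V$, we obtain
\begin{equation*}
F e_i + Y k_i = q^{-2} (e_i F + k_i Y), \qquad Y = \Tr_V (G (1 \otimes e_i)).
\end{equation*}
Comparison of weights gives $k_i Y = q^2 Y k_i$. Hence $F e_i = q^{-2} e_i F$, and, by taking adjoints, $F f_i = q^2 f_i F$. The first relation shows that $F u_{j - 1}$ is a multiple of $u_{j - 1}$. The second then shows that $F$ is a multiple of $q^{2 D}$. Since $\Phi$ is an isometry, the left hand side of (\ref{stat}) has trace one. This fixes the factor and completes the proof.

\begin{thebibliography}{99}

\bibitem{Bax82} R. J. Baxter, \emph{Exactly solved models in statistical mechanics}, Academic Press, London, 1982.

\bibitem{BLZ99} V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, \emph{Integrable structure of conformal field theory III. The Yang--Baxter relation}, Commun. Math. Phys. \textbf{200} (1999), 297--324.

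\bibitem{BGKNR14} H. Boos, F. G\"ohmann, A. Kl\"umper, Kh. S. Nirov and A. V. Razumov, \emph{Quantum groups and functional relations for higher rank}, J. Phys. A \textbf{47} (2014), 275201.

\bibitem{FH15} E. Frenkel and D. Hernandez, \emph{Baxter's relations and spectra of quantum integrable models}, Duke Math. J. \textbf{164} (2015), 2407--2460.

\bibitem{BHN18} H. Boos, A. Hutsalyuk and Kh. S. Nirov, \emph{On the calculation of the correlation functions of the $\mathfrak{sl}_3$-model by means of the reduced qKZ equation}, J. Phys. A \textbf{51} (2018), 445202.

\bibitem{KNR20} A. Kl\"umper, Kh. S. Nirov and A. V. Razumov, \emph{Reduced qKZ equation: general case}, J. Phys. A \textbf{53} (2020), 015202.

\bibitem{JKM73} J. D. Johnson, S. Krinsky and B. M. McCoy, \emph{Vertical-arrow correlation length in the eight-vertex model and the low-lying excitations of the XYZ Hamiltonian}, Phys. Rev. A \textbf{8} (1973), 2526--2547.

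\bibitem{BdVV83} O. Babelon, H. J. de Vega and C. M. Viallet, \emph{Exact excitation spectrum of the $Z_{n+1} \times Z_{n+1}$ generalized Heisenberg model}, Nucl. Phys. B \textbf{220} (1983), 283--301.

\bibitem{DFJMN93} B. Davies, O. Foda, M. Jimbo, T. Miwa and A. Nakayashiki, \emph{Diagonalization of the XXZ Hamiltonian by vertex operators}, Commun. Math. Phys. \textbf{151} (1993), 89--153.

\bibitem{JMMN92} M. Jimbo, K. Miki, T. Miwa and A. Nakayashiki, \emph{Correlation functions of the XXZ model for $\Delta < -1$}, Phys. Lett. A \textbf{168} (1992), 256--263.

\bibitem{JM95} M. Jimbo and T. Miwa, \emph{Algebraic analysis of solvable lattice models}, Amer. Math. Soc., Providence, 1995.

\bibitem{DO94} E. Date and M. Okado, \emph{Calculation of excitation spectra of the spin model related with the vector representation of the quantized affine algebra of type $A_n^{(1)}$}, Int. J. Mod. Phys. A \textbf{9} (1994), 399--417.

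\bibitem{Koy94} Y. Koyama, \emph{Staggered polarization of vertex models with $U_q(\widehat{sl}(n))$-symmetry}, Commun. Math. Phys. \textbf{164} (1994), 277--291.

\bibitem{Eti94} P. Etingof, \emph{On spectral theory of quantum vertex operators}, preprint, 1994.

\bibitem{BKU96} C. Borgs, R. Koteck\'y and D. Ueltschi, \emph{Low temperature phase diagrams for quantum perturbations of classical spin systems}, Commun. Math. Phys. \textbf{181} (1996), 409--446.

\bibitem{DFF96} N. Datta, R. Fern\'andez and J. Fr\"ohlich, \emph{Low-temperature phase diagrams of quantum lattice systems. I}, J. Stat. Phys. \textbf{84} (1996), 455--534.

\bibitem{KMT00} N. Kitanine, J. M. Maillet and V. Terras, \emph{Correlation functions of the XXZ Heisenberg spin-$1/2$ chain in a magnetic field}, Nucl. Phys. B \textbf{567} (2000), 554--582.

\bibitem{Koz18} K. K. Kozlowski, \emph{On condensation properties of Bethe roots associated with the XXZ chain}, Commun. Math. Phys. \textbf{357} (2018), 1009--1069.

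\bibitem{DGHMT21} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, \emph{Discontinuity of the phase transition for the planar random-cluster and Potts models with $q > 4$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 1363--1413.

\bibitem{ADW20} M. Aizenman, H. Duminil-Copin and S. Warzel, \emph{Dimerization and N\'eel order in different quantum spin chains through a shared loop representation}, Ann. Henri Poincar\'e \textbf{21} (2020), 2737--2774.

\bibitem{Tet82} M. G. Tetel'man, \emph{Lorentz group for two-dimensional integrable lattice systems}, Sov. Phys. JETP \textbf{55} (1982), 306--310.

\bibitem{Tha86} H. B. Thacker, \emph{Corner transfer matrices and Lorentz invariance on a lattice}, Physica D \textbf{18} (1986), 348--359.

\bibitem{IMP15} E. Ilievski, M. Medenjak and T. Prosen, \emph{Quasilocal conserved operators in the isotropic Heisenberg spin-$1/2$ chain}, Phys. Rev. Lett. \textbf{115} (2015), 120601.

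\bibitem{Doy15} B. Doyon, \emph{Lower bounds for ballistic current and noise in non-equilibrium quantum steady states}, Nucl. Phys. B \textbf{892} (2015), 190--210.

\bibitem{HW05} M. B. Hastings and X.-G. Wen, \emph{Quasiadiabatic continuation of quantum states}, Phys. Rev. B \textbf{72} (2005), 045141.

\bibitem{BMNS12} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, \emph{Automorphic equivalence within gapped phases of quantum lattice systems}, Commun. Math. Phys. \textbf{309} (2012), 835--871.

\bibitem{ADHH17} D. Abanin, W. De Roeck, W. W. Ho and F. Huveneers, \emph{A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems}, Commun. Math. Phys. \textbf{354} (2017), 809--827.

\bibitem{LR72} E. H. Lieb and D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Commun. Math. Phys. \textbf{28} (1972), 251--257.

\bibitem{NSY19} B. Nachtergaele, R. Sims and A. Young, \emph{Quasi-locality bounds for quantum lattice systems. I}, J. Math. Phys. \textbf{60} (2019), 061101.

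\bibitem{BKR78} O. Bratteli, A. Kishimoto and D. W. Robinson, \emph{Ground states of quantum spin systems}, Commun. Math. Phys. \textbf{64} (1978), 41--48.

\bibitem{BR97} O. Bratteli and D. W. Robinson, \emph{Operator algebras and quantum statistical mechanics 2}, 2nd ed., Springer, Berlin, 1997.

\bibitem{Jim86} M. Jimbo, \emph{A $q$-analogue of $U(\mathfrak{gl}(N + 1))$, Hecke algebra, and the Yang--Baxter equation}, Lett. Math. Phys. \textbf{11} (1986), 247--252.

\bibitem{DJO93} E. Date, M. Jimbo and M. Okado, \emph{Crystal base and $q$-vertex operators}, Commun. Math. Phys. \textbf{155} (1993), 47--69.

\bibitem{Kas02} M. Kashiwara, \emph{On level-zero representations of quantized affine algebras}, Duke Math. J. \textbf{112} (2002), 117--175.

\bibitem{Nak04} H. Nakajima, \emph{Extremal weight modules of quantum affine algebras}, Adv. Stud. Pure Math. \textbf{40} (2004), 343--369.

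\bibitem{KKMMNN92b} S.-J. Kang, M. Kashiwara, K. C. Misra, T. Miwa, T. Nakashima and A. Nakayashiki, \emph{Perfect crystals of quantum affine Lie algebras}, Duke Math. J. \textbf{68} (1992), 499--607.

\bibitem{OS08} M. Okado and A. Schilling, \emph{Existence of Kirillov--Reshetikhin crystals for nonexceptional types}, Represent. Theory \textbf{12} (2008), 186--207.

\bibitem{Oka13} M. Okado, \emph{Simplicity and similarity of Kirillov--Reshetikhin crystals}, Contemp. Math. \textbf{602} (2013), 183--194.

\bibitem{Her06} D. Hernandez, \emph{The Kirillov--Reshetikhin conjecture and solutions of $T$-systems}, J. Reine Angew. Math. \textbf{596} (2006), 63--87.

\bibitem{Cha02} V. Chari, \emph{Braid group actions and tensor products}, Int. Math. Res. Not. (2002), no. 7, 357--382.

\bibitem{KKMMNN92a} S.-J. Kang, M. Kashiwara, K. C. Misra, T. Miwa, T. Nakashima and A. Nakayashiki, \emph{Affine crystals and vertex models}, Int. J. Mod. Phys. A \textbf{7}, Suppl. 1A (1992), 449--484.

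\end{thebibliography}

\end{document}
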